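\documentclass{amsart}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sD}{\mathsf D}
\newcommand{\vol}{\mathrm{vol}}

\subjclass[2020]{Primary 37C30; Secondary 37D30, 37C40, 37H99}
\keywords{Higher order response, Markov operator, partial hyperbolicity, $u$-Gibbs state}

\begin{document}
\title[Response to all orders without a spectral gap]{Response to all orders of random and deterministic dynamical systems without a spectral gap}
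\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the quadratic response theorem of Galatolo and Sedro to every order and to resolvents that lose regularity. We then construct such a resolvent for random and deterministic partially hyperbolic systems with subexponential growth along the center, assuming only that suitable time averages of the unperturbed system converge rapidly. This yields asymptotic expansions to all orders for the physical measures, $u$-Gibbs states and center Lyapunov exponents of arbitrary smooth perturbations. In particular, Dolgopyat's differentiability theorem for partially hyperbolic systems holds to all orders, and needs neither a group action along the center nor mixing. When the center grows polynomially, our averaging condition is necessary and sufficient for response to all orders under all smooth Markov perturbations.
\end{abstract}

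\maketitle

\textbf{Response theory describes how long time averages change when a system is slightly modified. Terms beyond the linear one are well understood when the transfer operator has a spectral gap. For systems with a neutral direction, such as an Anosov flow observed at integer times or a chaotic map coupled to a rotation, a gap that survives perturbation may be unknown or absent, and the perturbed system may have many equilibria. We show that for a large class of these systems all the relevant equilibria share one Taylor expansion, to every order. The perturbation may be deterministic or random.}

\section{Introduction}

\noindent\textbf{Response of random and deterministic systems.}
Let $L_\delta$ be the transfer operators of a family of systems, and let $h_\delta$ be stationary measures. The family has response of order $N$ if, in a suitable topology,
\[
h_\delta=h_0+\delta u_1+\dots+\delta^Nu_N+o(\delta^N).
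\]
For hyperbolic attractors the linear term and the formulas for the higher terms are due to Ruelle \cite{R1,R2}. Gou\"ezel and Liverani \cite{GL} obtain every order from uniform Lasota--Yorke inequalities, and Sedro \cite{S} from a fixed point theorem in scales of Banach spaces. Hairer and Majda \cite{HM} treat the first order for Markov processes. Galatolo and Sedro \cite[Theorems 1 and 7]{GS} reach order two for random and deterministic systems at once, asking for convergence to equilibrium and a resolvent only at $\delta=0$. In these frameworks the perturbation may lose regularity, but $(Id-L_0)^{-1}$ has to be bounded from some space to itself.

\noindent\textbf{Response in the presence of neutral directions.}
The closest earlier result is Dolgopyat's theorem \cite{D}. It concerns a rapidly mixing partially hyperbolic diffeomorphism whose center bundle is tangent to an abelian group action commuting with the map. It states that the $u$-Gibbs states of any smooth perturbation have \emph{linear} response.

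Higher orders are known in cases with a stable spectral gap. These include Anosov flows perturbed among flows \cite{BL}, and maps near stably ergodic circle extensions of $x\mapsto\ell x$, treated by Zhang \cite{Z}. Zhang also constructs exponentially mixing partially hyperbolic maps without linear response, so some restriction on the center is needed. Tsujii and Zhang \cite{TZ} recently proved exponential convergence to equilibrium near the time-one map of a generic volume preserving Anosov flow in dimension three. Recent response results for skew products are in \cite{AB,DH}. Without a gap, linear response is also known for intermittent maps (see e.g.\ \cite{K}). For Diophantine rotations and random isometries, cohomological equations are used to expand invariant measures in \cite{GSo,DK,M}.

\noindent\textbf{Higher order response and the present paper.}
We remove three restrictions from the theorem of \cite{GS}: the order is arbitrary, the resolvent may lose regularity, and convergence to equilibrium is not required. This abstract step is short, and the recursion for the coefficients is the classical one. The main work is to find, for systems with neutral directions, a space on which the resolvent and the derivatives of $L_\delta$ can be composed any number of times. We use the distributions that are microlocally smooth at the annihilator of the center-stable bundle.

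Several tools are borrowed. The space is modelled on H\"ormander's wave front spaces \cite[Chapter 8]{H}, and Fourier analysis in cones was brought to hyperbolic dynamics in \cite{BT,FRS}. Regularization along expanded discs goes back to \cite{PS}, and the removal of tangential derivatives by integration by parts is as in \cite{GL}. Rapidly convergent weighted averages are known for rotations \cite{DY}. To our knowledge Theorems \ref{thm:res}, \ref{thm:main} and \ref{thm:conv} and Corollary \ref{cor:lyap} are new. We know of no earlier proof of quadratic response in the generality of \cite{D}.

\noindent\textbf{Plan of the paper and main results.}
Sections \ref{sec:finite} and \ref{sec:all} contain the abstract theorems. In Section \ref{sec:res} we construct the resolvent from a rapid averaging condition (Theorem \ref{thm:res}). Section \ref{sec:resp} proves the main result, response to all orders (Theorem \ref{thm:main}), and its converse (Theorem \ref{thm:conv}). It ends with applications to mixing systems, to Lyapunov exponents, and to an example whose resolvent is unbounded in every norm.

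\section{Response of finite order}\label{sec:finite}

Let $\cD$ be a vector space with a linear form called the mass. Let $\cX\subset\cD$ be a subspace, and let $V$ be the space of elements of $\cX$ with zero mass. We consider mass preserving linear maps $L_\delta:\cX\to\cD$, $0\le\delta<\bar\delta$, with $L_0\cX\subset\cX$. A \emph{stationary vector} of $L_\delta$ is a fixed point of mass one.

\begin{theorem}[Response of order $N$]\label{thm:finite}
Let $h_\delta$ be stationary vectors, and let $B_0,\dots,B_N$, $B_1',\dots,B_N'$ be normed subspaces of $\cX$. Assume the following, for $1\le j\le N$.
\begin{itemize}
\item[(HR1)] (stability) $\|h_\delta-h_0\|_{B_0}\to0$.
\item[(HR2)] (resolvent with loss) $Id-L_0$ is injective on $V$. Its inverse $R$ is defined on $V\cap B_j'$ and maps this space boundedly into $B_j$.
\item[(HR3)] (small perturbation) $\|L_\delta-L_0\|_{B_{j-1}\to B_j'}=O(\delta)$.
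\item[(HR4)] (derivatives) There are vectors $A_lu_i\in V\cap B'_{i+l}$, for $l\ge1$ and $i+l\le N$, such that, with
\begin{equation}\label{eq:coef}
u_0=h_0,\qquad u_j=R\sum_{i<j}A_{j-i}u_i,
\end{equation}
the vector $e_{ij}:=(L_\delta-L_0)u_i-\sum_{l=1}^{j-i}\delta^lA_lu_i$ is $o(\delta^{j-i})$ in $B_j'$ for $i<j$.
\end{itemize}
Then $\|h_\delta-\sum_{j=0}^N\delta^ju_j\|_{B_N}=o(\delta^N)$.
\end{theorem}

\begin{remark}
The quadratic response theorem of \cite{GS} is the case $N=2$, with $B_0=B_s$, $B_1=B_1'=B_w$ and $B_2=B_2'=B_{ww}$ in the notation of that paper. There (HR1) is deduced from (LR1), (LR2) and (LR4). Assumptions (LR3) and (QR3) give (HR2), while (LR4), (QR1) and (QR2) give (HR3) and (HR4).
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Put $r_{-1}=h_\delta$, and $r_j=h_\delta-\sum_{i\le j}\delta^iu_i\in V$ for $j\ge0$. Stationarity gives $(Id-L_0)r_0=(L_\delta-L_0)h_\delta$. Inserting $h_\delta=r_{j-1}+\sum_{i<j}\delta^iu_i$ on the right and using \eqref{eq:coef}, we get
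\begin{equation}\label{eq:rem}
(Id-L_0)r_j=(L_\delta-L_0)r_{j-1}+\sum_{i<j}\delta^ie_{ij}\qquad(j\ge0).
\end{equation}
If $r_{j-1}=o(\delta^{j-1})$ in $B_{j-1}$, the right side is $o(\delta^j)$ in $B_j'$, so $r_j=o(\delta^j)$ in $B_j$. The induction starts with (HR1).
\end{proof}

\section{Response to all orders}\label{sec:all}

To reach all orders it is convenient not to name the norms. Suppose some subsets of $\cX$ are declared \emph{bounded}. We require that points be bounded, and that subsets, finite unions, multiples and absolutely convex hulls of bounded sets be bounded. For vectors $v$ and numbers $t>0$ depending on parameters, $v=O(t)$ means that all the $v/t$ lie in one bounded set. When $\delta$ is a parameter, this is required only for small $\delta>0$.

\begin{definition}
The operator $L_0$ has a \emph{resolvent on $\cX$} if $Id-L_0:V\to V$ is bijective and its inverse $R$ sends bounded sets to bounded sets. The family $L_\delta$ is a \emph{smooth perturbation} if there are linear maps $A_l:\cX\to V$ such that, for every $N\ge0$ and every bounded set $S$,
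\[
(L_\delta-L_0)u-\sum_{l=1}^N\delta^lA_lu=O(\delta^{N+1})\quad\text{uniformly in }u\in S.
\]
\end{definition}

\begin{theorem}[Response to all orders]\label{thm:all}
Suppose $L_0$ has a resolvent on $\cX$ and a stationary vector $h_0$, and $L_\delta$ is a smooth perturbation. Define $u_j$ by \eqref{eq:coef}. Then, for every $N$,
\[
h_\delta=\sum_{j=0}^N\delta^ju_j+O(\delta^{N+1}),
\]
uniformly over all stationary vectors $h_\delta$ of $L_\delta$ in a given bounded set.
\end{theorem}

\begin{proof}
We have $r_{-1}=O(1)$ and $e_{ij}=O(\delta^{j-i+1})$. By \eqref{eq:rem}, $r_{j-1}=O(\delta^j)$ implies $r_j=O(\delta^{j+1})$.
\end{proof}

\section{The resolvent of a system with neutral directions}\label{sec:res}

\subsection{Neutral systems and their space of distributions}

Let $M$ be a compact smooth manifold of dimension $d$, possibly with boundary. We embed it in some $\R^{d'}$ and use the induced metric and the normalized volume $m$. A function $\psi$ is identified with $\psi\,dm$. We take $\cD=C^\infty(M)'$, with mass $u(1)$.

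Let $\cF\subset C^\infty(M,M)$ be a compact set of local diffeomorphisms with values in the interior of $M$. Let $f_\omega$ be a random element of $\cF$. The annealed transfer operator is
\[
(L_0u)(\varphi)=\E\,u(\varphi\circ f_\omega).
\]
A deterministic system is the case $\cF=\{f\}$.

\begin{definition}
The system is \emph{neutral} if there is a continuous subbundle $F\subset TM$, with $Df(F_x)=F_{f(x)}$ for all $f\in\cF$, satisfying two conditions.
\begin{itemize}
\item[(N1)] There are $C$ and $\lambda_0<1$ such that, for all $f_1,\dots,f_n\in\cF$, the map induced by $D(f_n\cdots f_1)$ on $TM/F$ has inverse of norm at most $C\lambda_0^n$.
\item[(N2)] $\log\Gamma(n)=o(n)$, where
\[
\Gamma(n):=(n+1)\sup\big\{1,\ \|D(f_k\cdots f_1)|_F\|:\ k\le n,\ f_i\in\cF\big\}.
\]
\end{itemize}
\end{definition}

For a partially hyperbolic diffeomorphism one takes $F=E^s\oplus E^c$. The extreme cases $F=0$ and $F=TM$ are allowed, and $F$ need not be smooth or integrable. We write $d_u$ for its codimension.

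An \emph{averaging sequence} is a sequence of real polynomials $P_n$, $n\geq0$, with $\deg P_n\le n$ and $P_n(1)=1$, whose coefficients have uniformly bounded $\ell^1$ norm. Our only statistical assumption is the following.
\begin{itemize}
\item[(RA)] (rapid averaging) There is $r$ such that for every $s$ there are $k$, $C$ and an averaging sequence with
\[
|(P_n(L_0)\psi)(\varphi)|\le C\,\Gamma(n)^{-s}\|\psi\|_{C^r}\|\varphi\|_{C^k}
\]
for all $n$ and all smooth $\varphi,\psi$ with $\int\psi\,dm=0$.
\end{itemize}
With $P_n(z)=z^n$ this is a rate of convergence to equilibrium, and any exponential rate suffices. Other choices allow systems that are not mixing.

We now define $\cX$. An \emph{$\eta$-pair} consists of smooth functions $a:M\to\mathbb C$ and $\theta:M\to\R$ such that $\|d\theta\|\ge1$ and $\|d\theta|_F\|\le\eta\|d\theta\|$ at each point of the support of $a$.

\begin{definition}
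A set $S\subset\cD$ is \emph{bounded} if the following hold.
\begin{itemize}
\item[(B1)] Its elements are supported in a common compact subset of the interior of $M$, and satisfy $|u(\varphi)|\le C\|\varphi\|_{C^p}$ with common $C$ and $p$.
\item[(B2)] There is $\eta>0$ such that, for every $q$ and every $C^\infty$-bounded set of $\eta$-pairs, $\tau^q|u(ae^{i\tau\theta})|$ is bounded uniformly in $u\in S$, $\tau>0$ and $(a,\theta)$.
\end{itemize}
The space $\cX$ is the union of the bounded sets.
\end{definition}

By (B1), only large $\tau$ matter in (B2). The goal of this section is the next result.

\begin{theorem}\label{thm:res}
If a neutral system satisfies (RA), then $L_0$ has a resolvent on $\cX$. If (RA) holds with $P_n(z)=z^n$, then $Ru=\sum_{n\ge0}L_0^nu$ in $\cD$ for all $u\in V$.
\end{theorem}

We say that $u$ is \emph{dominated} by a set $S$ if $|u(\varphi)|\le\sup_{v\in S}|v(\varphi)|$ for all $\varphi$. Sums and integrals of elements of $S$, with weights of total variation at most one, are dominated by $S$. The distributions dominated by a bounded set form a bounded set. We will also use interpolation.

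\begin{lemma}\label{lem:interp}
Let $\{v_\alpha\}$ be bounded, and suppose $|v_\alpha(\varphi)|\le C\varepsilon_\alpha^2\|\varphi\|_{C^k}$ with $0<\varepsilon_\alpha\le1$. Then $v_\alpha=O(\varepsilon_\alpha)$.
\end{lemma}

\begin{proof}
Condition (B1) is clear. For $\tau\ge1$, the number $|v_\alpha(ae^{i\tau\theta})|$ is at most $C\varepsilon_\alpha^2\tau^k$, and also at most $C_q\tau^{-2q-k}$. The geometric mean of these bounds gives (B2).
\end{proof}

\subsection{Regularization along expanded discs}

A \emph{plane} is a $d_u$-dimensional subspace of some $T_xM$. We identify it with the orthogonal projection of $\R^{d'}$ onto it. A \emph{cone} is a compact set of planes transverse to $F$.

\begin{lemma}\label{lem:cone}
For every cone $\cK$ there are a cone $\cK'$, a $C^1$ neighborhood $\cU$ of $\cF$, and constants $C$ and $\lambda<1$ with the following property. Let $\Pi_0\in\cK$, $g_i\in\cU$, and let $\Pi_n$ be the image of $\Pi_0$ under $g_n\cdots g_1$. Then $\Pi_n\in\cK'$. For $k\le n$, the map $D(g_n\cdots g_{k+1}):\Pi_k\to\Pi_n$ has inverse of norm at most $C\lambda^{n-k}$, and the map induced between the Grassmannians of the two tangent spaces has derivative of norm at most $C$ at $\Pi_k$.
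\end{lemma}

\begin{proof}
Choose a continuous complement $E$ of $F$, and write transverse planes as graphs of maps $\Theta:E\to F$. The derivative of a composition of $n_0$ maps of $\cF$ has the form $(e,v)\mapsto(\alpha e,\zeta e+\beta v)$. It acts by $\Theta\mapsto(\zeta+\beta\Theta)\alpha^{-1}$. By (N1) and (N2) we can fix $n_0$ so that $\|\alpha^{-1}\|\max(1,\|\beta\|)\le1/4$ always.

For large $\kappa$, the set $\{\|\Theta\|\le\kappa\}$ contains $\cK$ and is sent into $\{\|\Theta\|\le\kappa/2\}$ with derivative at most $1/4$. Moreover $E$-components are expanded by at least $4$. These three properties, each weakened by a factor $2$, persist on this set of planes for compositions of $n_0$ maps in a small $\cU$. At intermediate times the planes stay in a larger cone. Cutting time into blocks of length $n_0$ gives the result.
\end{proof}

A \emph{disc} is a smooth immersion $\gamma$ of an open subset of $\R^{d_u}$ into $M$. Let $\Pi$ be its field of tangent planes and $\vol_\gamma$ its induced volume. For a vector valued function $Z$ on the domain, $\nabla Z$ is the gradient in the induced metric, viewed in $\R^{d'}$. Thus $\nabla\gamma=\Pi$, and $\nabla$ can be iterated componentwise. We put
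\[
|Z|_q=\sum_{i\le q}|\nabla^iZ|,\qquad\|Z\|_q=\int|Z|_q\,d\vol_\gamma .
\]
For a compactly supported scalar $Z$ we have
\begin{equation}\label{eq:ibp}
\int\nabla Z\,d\vol_\gamma=-\int Z\,\mathbf H\,d\vol_\gamma,
\end{equation}
where the mean curvature vector $\mathbf H$ is a trace of $\nabla\Pi$.

Let $\gamma_0$ be a disc with planes in $\cK$ and with $\sup|\Pi_0|_q<\infty$ for all $q$. Let $g_1,g_2,\dots$ belong to a $C^\infty$-bounded subset $\cU'$ of $\cU$, and put $\gamma_n=g_n\circ\gamma_{n-1}$. These discs have the same domain. Objects with index $n$ are measured using $\gamma_n$. We have
\[
\nabla_{n+1}=T_n\nabla_n,\qquad d\vol_{\gamma_n}=J_n\,d\vol_{\gamma_{n+1}},
\]
where $T_n$ is the transpose of $(Dg_{n+1}|_{\Pi_n})^{-1}\Pi_{n+1}$. Lemma \ref{lem:cone} gives $\|T_{n-1}\cdots T_k\|\le C\lambda^{n-k}$.

Call a sequence of functions \emph{geometric} if it is obtained by evaluating at $(\gamma_n,\Pi_n)$ a $C^\infty$-bounded sequence of functions on the Grassmann bundle. Both $T_n$ and $J_n$ are geometric. In the next lemma $C_q$ depends only on $\cK$, $\cU'$ and the bounds in the hypotheses, while $C_q^*$ depends only on $q$, $\cK$ and $\cU'$.

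\begin{lemma}\label{lem:reg}
For every $q$ the following hold.
\begin{enumerate}
\item $|\Pi_n|_q\le C_q$ for all $n$, and $|\Pi_n|_q\le C_q^*$ for all large $n$.
\item Let $\rho_{n+1}=J_nW_n\rho_n$, where the matrices $W_n$ are geometric and satisfy $\|W_{n-1}\cdots W_k\|\le C\Gamma(n-k)^j$. Then $\|\rho_n\|_q\le C_q\Gamma(n)^j\|\rho_0\|_q$. If $W_n=1$ and $\|\rho_0\|_q<\infty$, then $\limsup_n\|\rho_n\|_q\le C_q^*\|\rho_0\|_0$.
\item $|\nabla_n^q\gamma_0|\le C_q\lambda^{n/2}$ if $q\ge1$.
\end{enumerate}
\end{lemma}

The point of item (2) is that the exponent of $\Gamma(n)$ does not depend on $q$.

\begin{proof}
We use induction on $q$, the case $q=0$ being immediate. If $|\Pi_n|_{q-1}$ is bounded, so is $|T_n|_{q-1}$, and the Leibniz rule gives
\begin{equation}\label{eq:chain}
\nabla_{n+1}^qZ=T_n^{\otimes q}\nabla_n^qZ+O\Big(\sum_{1\le i<q}|\nabla_n^iZ|\Big).
\end{equation}

(1) Write $\Pi_{n+1}=\Phi_n(\gamma_n,\Pi_n)$. Extend $\Phi_n(x,\cdot)$ to nearby matrices by the nearest point retraction onto the Grassmannian of $T_xM$. Let $G_n$ be its derivative in the second variable at $(\gamma_n,\Pi_n)$. By Lemma \ref{lem:cone}, $\|G_{n-1}\cdots G_k\|\le C$. Since $\nabla_n\gamma_n=\Pi_n$, the chain rule and \eqref{eq:chain} give
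\[
\nabla_{n+1}^q\Pi_{n+1}=(T_n^{\otimes q}\otimes G_n)\nabla_n^q\Pi_n+O(1).
\]
Products of $l$ consecutive linear parts have norm at most $C\lambda^l$, so iteration gives the first bound. For large $n$ the error term is controlled by $C^*_{q-1}$, and the contribution of earlier times tends to zero. This gives the second bound.

(2) By (1) and \eqref{eq:chain},
\[
\nabla_{n+1}^q\rho_{n+1}=J_n\big[(T_n^{\otimes q}\otimes W_n)\nabla_n^q\rho_n+O(|\rho_n|_{q-1})\big].
\]
Iterate this identity and integrate. The factors $J_n$ cancel the changes of volume. With $c_l=\lambda^l\Gamma(l)^j$ we obtain
\[
\int|\nabla_n^q\rho_n|\,d\vol_{\gamma_n}\le Cc_n\|\rho_0\|_q+C\sum_{k<n}c_{n-1-k}\|\rho_k\|_{q-1}.
\]
By (N2), $\sum c_l<\infty$, and the first claim follows by induction. For the second, note that by (1) the constant multiplying the terms with large $k$ depends only on $q$, $\cK$ and $\cU'$.

(3) Take $Z=\gamma_0$ in \eqref{eq:chain}. The error is $O(\lambda^{n/2})$ by induction, and $\sum_{k\le n}\lambda^{n-k}\lambda^{k/2}\le C\lambda^{n/2}$.
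\end{proof}

\subsection{Layers and the growth of the transfer operator}

Let $\sD$ be the gradient on $M$, viewed in $\R^{d'}$ and iterated componentwise. For a smooth compactly supported function $\rho$ on a disc, with values in $(\mathbb C^{d'})^{\otimes j}$, put
\[
[\gamma,\rho]_j(\varphi)=\int\big\langle(\sD^j\varphi)\circ\gamma,\rho\big\rangle\,d\vol_\gamma ,
\]
with the bilinear pairing. A \emph{layer of order $j$} on $\gamma$ is a sum $\sum_{i\le j}[\gamma,\rho^i]_i$, with given coefficients $\rho^i$. Its \emph{$q$-size} is $\sum_i\|\rho^i\|_q$. A family of layers of order $j$ is \emph{regular} if its planes lie in one cone and, for each $q$, both $|\Pi|_q$ and the $q$-sizes are uniformly bounded.

\begin{lemma}\label{lem:phase}
For every cone $\cK$ there is $\eta>0$ with the following property. Let $u$ be a layer of order $j$, with planes in $\cK$ and $q$-size at most one. Then $|u(ae^{i\tau\theta})|\le C\tau^{j-q}$ for all $\eta$-pairs and $\tau\ge1$. The constant depends only on $\cK$, $j$, $q$, $\sup|\Pi|_q$ and the $C^{j+q+1}$ norms of $a$ and $\theta$.

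In particular, a regular family supported in a compact subset of the interior of $M$ is bounded.
\end{lemma}

\begin{proof}
By transversality, $\|\xi\|\le C_0(\|\xi|_\Pi\|+\|\xi|_F\|)$ for covectors $\xi$ and $\Pi\in\cK$. With $\eta=1/(2C_0)$, the function $\vartheta=\theta\circ\gamma$ satisfies $|\nabla\vartheta|\ge\eta$ on the support of $a\circ\gamma$. The derivatives $\sD^i$, $i\le j$, cost a factor at most $C\tau^j$. Now integrate by parts $q$ times, using \eqref{eq:ibp} and
\[
e^{i\tau\vartheta}=(i\tau)^{-1}|\nabla\vartheta|^{-2}\,\nabla\vartheta\cdot\nabla e^{i\tau\vartheta}.\qedhere
\]
\end{proof}

Conversely, bounded sets are made of layers.

\begin{lemma}\label{lem:dec}
Let $S$ be bounded. There is a regular family $\cR$ of some order $j$, supported in a compact subset of the interior of $M$, which dominates every $u\in S$. Moreover, for every $\Lambda\ge1$ we can write
\[
u=\psi+\Lambda^{-1}w,
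\]
where $w$ has zero mass and is dominated by $\cR$, and $\psi$ is smooth with $\|\psi\|_{C^r}\le C_r\Lambda^{j+r}$ for all $r$. The constants $C_r$ do not depend on $u$ or $\Lambda$.
\end{lemma}

\begin{proof}
Let $p$ and $\eta$ be as in (B1) and (B2). At a point of the common support, take coordinates $x=(y,z)\in\R^{d_u}\times\R^{d-d_u}$ in which $F=\{y=0\}$ at that point. Write covectors as $\xi=(\xi',\xi'')$. Choose $c>0$ small, and then shrink the chart, so that on its closure:
\begin{itemize}
\item $|\xi''|\le c|\xi'|$ implies $\|\xi|_F\|\le\eta\|\xi\|$;
\item all planes $z=\Theta y$ with $\|\Theta\|\le1/c$ are transverse to $F$.
\end{itemize}
After a dilation we may take the chart to be the cube $(-\pi,\pi)^d$. By a finite partition of unity it suffices to treat $\chi u$, with $\chi$ supported in one such cube. Let $\tilde\chi$ be a cutoff in the cube, equal to one near the support of $\chi$. Then
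\[
\chi u=\sum_{\xi\in\mathbb Z^d}c_\xi\,\tilde\chi e^{i\xi\cdot x}dx,\qquad
c_\xi=(2\pi)^{-d}u(\chi e^{-i\xi\cdot x}),\qquad|c_\xi|\le C(1+|\xi|)^p.
\]
By (B2), the coefficients with $|\xi''|\le c|\xi'|$ decay faster than any power, uniformly on $S$. These terms add up to a $C^\infty$-bounded set of densities. Slicing along $z=\mathrm{const}$ shows that these densities are dominated by a regular family of order zero.

If $|\xi''|>c|\xi'|$, put $\Theta_\xi y=-(\xi'\cdot y)\xi''/|\xi''|^2$ and $v=(0,\xi''/|\xi''|)$. Then $\|\Theta_\xi\|\le1/c$, and $e^{i\xi\cdot x}$ is constant on each plane $z=z_0+\Theta_\xi y$. With $j=p+d+1$ we have
\[
\int\tilde\chi e^{i\xi\cdot x}\varphi\,dx=\Big(\frac{i}{|\xi''|}\Big)^j\int e^{i\xi\cdot x}\,\partial_v^j(\tilde\chi\varphi)\,dx.
\]
Slice the last integral along these planes. This shows that $|\xi|^j\tilde\chi e^{i\xi\cdot x}dx$ is dominated by a regular family of order $j$ that does not depend on $\xi$. Also
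\[
\sum_{|\xi|\ge\Lambda}|c_\xi|\,|\xi|^{-j}\le C\Lambda^{-1}.
\]
The case $\Lambda=1$ proves the first claim, with $\cR$ a fixed multiple of the union of the families found.

For the second claim, let $\Lambda^{-1}w$ be the sum of the terms with $|\xi''|>c|\xi'|$ and $|\xi|\ge\Lambda$. Let $\psi$ be the sum of the others, so that $\|\psi\|_{C^r}\le C_r\Lambda^{p+d+r}$. The mass of $w$ is bounded. We make it zero by moving a multiple of a fixed smooth density, supported in the interior, from $\Lambda^{-1}w$ to $\psi$, and we enlarge $\cR$ accordingly.
\end{proof}

\begin{proposition}\label{prop:growth}
For every bounded set $S$ there is $b\geq0$ such that $L_0^nu=O(\Gamma(n)^b)$, uniformly in $u\in S$ and $n\ge0$. In particular $L_0\cX\subset\cX$.
\end{proposition}

\begin{proof}
Take $\cR$ from Lemma \ref{lem:dec}. Consider its discs and all their images under compositions of maps of $\cF$. By Lemmas \ref{lem:cone} and \ref{lem:reg}, these discs have planes in one cone and uniformly bounded $|\Pi|_q$. Put $b_0=0$ and $b_j=b_{j-1}+j+1$.

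\emph{Claim. The image under $f_n\cdots f_1$ of a layer of order $j$ on such a disc $\gamma_0$ is a layer of order $j$ on $\gamma_n$. Its $q$-size is at most $C_{j,q}\Gamma(n)^{b_j}$ times the original $(q+j)$-size.}

Given the claim, the images of the elements of $\cR$, divided by $\Gamma(n)^{b_j}$, form a regular family. This family is bounded by Lemma \ref{lem:phase}, and it dominates $\Gamma(n)^{-b_j}L_0^nu$. So it remains to prove the claim.

For $j=0$ it is Lemma \ref{lem:reg}(2). For $j\ge1$ we use induction, so it suffices to treat $[\gamma_0,\rho]_j$. Let $\mathsf N$ be the orthogonal projection onto the normal space of a disc inside $TM$. We make two observations.

First, $[\gamma,\rho]_j-[\gamma,\mathsf N^{\otimes j}\rho]_j$ is a layer of order $j-1$ with $q$-size at most $C\|\rho\|_{q+1}$. Indeed, $\rho-\mathsf N^{\otimes j}\rho$ is a sum of tensors having one slot either orthogonal to $TM$ or tangent to the disc. The components of $\sD$ are smooth vector fields spanning $TM$, so $\sD^j\varphi$ is symmetric up to smooth combinations of the $\sD^i\varphi$ with $i<j$. We may therefore assume that this slot belongs to the outermost derivative. If it is orthogonal to $TM$, the term vanishes. If it is tangent to the disc, the term involves $\nabla((\sD^{j-1}\varphi)\circ\gamma)$, and we apply \eqref{eq:ibp}.

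Second, extend $Df$ by zero on $(TM)^\perp$. By the chain rule,
\[
(f_{n+1})_*[\gamma_n,\rho]_j-[\gamma_{n+1},J_n(Df_{n+1})^{\otimes j}\rho]_j
\]
is a layer of order $j-1$ on $\gamma_{n+1}$ with $q$-size at most $C\|\rho\|_q$.

Now define
\[
\rho_0=\mathsf N_0^{\otimes j}\rho,\qquad\rho_{n+1}=J_nW_n\rho_n,\qquad W_n=(\mathsf N_{n+1}Df_{n+1}\mathsf N_n)^{\otimes j}.
\]
Tangent planes are sent to tangent planes, so for $k<n$
\[
W_{n-1}\cdots W_k=(\mathsf N_nD(f_n\cdots f_{k+1})\mathsf N_k)^{\otimes j}.
\]
A unit vector of $TM$ is the sum of a vector of $\Pi_k$ and a vector of $F$ of bounded length. The image of the first is killed by $\mathsf N_n$. Hence the product has norm at most $C\Gamma(n-k)^j$, and Lemma \ref{lem:reg}(2) gives $\|\rho_n\|_q\le C_q\Gamma(n)^j\|\rho\|_q$. By the two observations,
\[
(f_n\cdots f_1)_*[\gamma_0,\rho]_j=[\gamma_n,\rho_n]_j+\sum_{k=0}^n(f_n\cdots f_{k+1})_*v_k,
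\]
where $v_k$ is a layer of order $j-1$ on $\gamma_k$ with $q$-size at most $C_q\Gamma(k)^j\|\rho\|_{q+1}$. Apply the induction hypothesis to each $v_k$. Since $n+1\le\Gamma(n)$, the claim follows.
\end{proof}

\subsection{Construction of the resolvent}

\begin{proof}[Proof of Theorem \ref{thm:res}]
\emph{Step 1. For every bounded $S\subset V$ and every $t>0$ there is an averaging sequence with $P_n(L_0)u=O(\Gamma(n)^{-t})$, uniformly in $u\in S$.}

Take $\cR$ and $j$ from Lemma \ref{lem:dec}. Take $b$ from Proposition \ref{prop:growth}, applied to the set of distributions dominated by $\cR$. Use (RA) with $s=(2b+2t)(j+r)+b+2t$. Write $u=\psi+\Lambda^{-1}w$ with $\Lambda=\Gamma(n)^{2b+2t}$. Then $\psi$ has zero mean, and for some $k$
\[
|(P_n(L_0)u)(\varphi)|\le C\big(\Gamma(n)^{-s}\Lambda^{j+r}+\Gamma(n)^b\Lambda^{-1}\big)\|\varphi\|_{C^k}\le C\,\Gamma(n)^{-b-2t}\|\varphi\|_{C^k}.
\]
The distributions $\Gamma(n)^{-b}P_n(L_0)u$ form a bounded set. Lemma \ref{lem:interp}, with $\varepsilon=\Gamma(n)^{-b-t}$, completes the step.

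\emph{Step 2. Inversion.} If $u\in V$ and $L_0u=u$, then $u=P_n(L_0)u\to0$ by Step 1. So $Id-L_0$ is injective on $V$.

Let $S\subset V$ be bounded, with exponent $b$ in Proposition \ref{prop:growth}. Let $S'\subset V$ be the bounded set of distributions dominated by $\{\Gamma(n)^{-b}L_0^nu:u\in S,\ n\ge0\}$. Apply Step 1 to $S'$ with $t=b+3$, and define polynomials $Q_n$ by
\[
1-P_n(z)=(1-z)Q_n(z).
\]
Then $Q_0=0$, $\deg Q_n<n$, and the coefficients of $Q_n$ have $\ell^1$ norm at most $Cn$. So for $u\in S$, both $Q_n(L_0)u$ and $Q_{n+1}(L_0)u$ lie in $C\Gamma(n)^{b+1}S'$. The identity
\[
Q_{n+1}-Q_n=P_nQ_{n+1}-P_{n+1}Q_n
\]
now gives $(Q_{n+1}-Q_n)(L_0)u=O(\Gamma(n)^{-2})$. As $\sum\Gamma(n)^{-2}<\infty$, the limit $Ru=\lim Q_n(L_0)u$ exists in $\cD$, and $R(S)$ is a bounded subset of $V$. Finally,
\[
(Id-L_0)Ru=u-\lim_nP_n(L_0)u=u.
\]
If $P_n=z^n$, then $Q_n=1+\dots+z^{n-1}$, which gives the series.
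\end{proof}

\section{Response to all orders in systems with neutral directions}\label{sec:resp}

We fix a neutral system. Let $g_{\delta,\omega}:M\to M$ be random maps with $g_{0,\omega}=f_\omega$. We assume that $(\delta,x)\mapsto g_{\delta,\omega}(x)$ is $C^\infty$, with each derivative bounded uniformly in $\omega$, and we put
\begin{equation}\label{eq:Ldelta}
(L_\delta u)(\varphi)=\E\,u(\varphi\circ g_{\delta,\omega}).
\end{equation}
This covers every smooth deterministic family. It also covers bounded noise of amplitude $\delta$ with an arbitrary law. The perturbed maps need not preserve $F$ or be neutral.

\subsection{Taylor expansion of the transfer operators}

\begin{proposition}\label{prop:smooth}
The family \eqref{eq:Ldelta} is a smooth perturbation, with
\begin{equation}\label{eq:Al}
(A_lu)(\varphi)=\frac1{l!}\,\E\,u\big(\partial_\delta^l(\varphi\circ g_{\delta,\omega})|_{\delta=0}\big).
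\end{equation}
\end{proposition}

\begin{proof}
Let $S$ be bounded, with parameter $\eta$ in (B2). By Taylor's formula with integral remainder and domination, it suffices to show that for each $l$ the distributions
\[
\varphi\mapsto u\big(\partial_\delta^l(\varphi\circ g_{\delta,\omega})\big),\qquad u\in S,\ \delta\text{ small},\ \omega\text{ arbitrary},
\]
form a bounded set. Condition (B1) is clear.

Write $g=g_{\delta,\omega}$. The maps of $\cF$ preserve the continuous bundle $F$. Hence there is $\eta'>0$ such that, for small $\delta$, the inequality $\|\xi|_F\|\le\eta'\|\xi\|$ implies $\|(g^*\xi)|_F\|\le\eta\|g^*\xi\|$. Also $C_0\|g^*\xi\|\ge\|\xi\|$ for a constant $C_0$. For $(a,\theta)$ in a $C^\infty$-bounded set of $\eta'$-pairs and $\tau\ge1$,
\[
\partial_\delta^l\big((ae^{i\tau\theta})\circ g\big)=\tau^l\,\tilde a\,e^{i\tau\theta\circ g}.
\]
Here $\tilde a$ is supported in $g^{-1}(\operatorname{supp}a)$ and is $C^\infty$-bounded uniformly in all parameters. So the pairs $(\tilde a,C_0\,\theta\circ g)$ form a $C^\infty$-bounded set of $\eta$-pairs, and (B2) follows.
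\end{proof}

\subsection{Stationary measures and their response}

Fix a cone $\cK$ whose interior contains a plane at every point of $M$. A probability measure $\sigma$ is \emph{admissible} if it is an average of absolutely continuous probability measures on discs with planes in $\cK$. A \emph{natural measure} of $L_\delta$ is a weak limit point of $\frac1n\sum_{i<n}L_\delta^i\sigma$ for some admissible $\sigma$.

\begin{remark}
Natural measures are stationary. They exist, because every probability measure $\sigma\ll m$ is admissible. They include all absolutely continuous stationary measures. For a deterministic system they include all physical measures: take for $\sigma$ the normalized volume on the basin. If $f$ is a partially hyperbolic diffeomorphism and $\cK$ is a neighborhood of $E^u$, then for small $\delta$ they include every $u$-Gibbs state of $g_\delta$, that is, every invariant probability measure with absolutely continuous conditionals on unstable leaves. Such a state is itself admissible.
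\end{remark}

\begin{proposition}\label{prop:nat}
The natural measures of all the $L_\delta$ with $\delta$ small form a bounded set.
\end{proposition}

\begin{proof}
Condition (B1) holds with $p=0$. For small $\delta$, all the $g_{\delta,\omega}$ lie in the neighborhood $\cU$ of Lemma \ref{lem:cone}. Take $\eta$ from Lemma \ref{lem:phase} for the cone $\cK'$, and fix a $C^\infty$-bounded set of $\eta$-pairs.

Let $\sigma$ be a probability measure with smooth compactly supported density on a disc with planes in $\cK$. After shrinking the disc, each $|\Pi_0|_q$ is bounded. For any sequence $g_i=g_{\delta,\omega_i}$, Lemmas \ref{lem:reg} and \ref{lem:phase} give
\[
\limsup_n\big|\big((g_n\cdots g_1)_*\sigma\big)(ae^{i\tau\theta})\big|\le C_q\tau^{-q}\qquad(\tau\geq1),
\]
with $C_q$ independent of $\sigma$, $\delta$ and the sequence. By approximation in total variation, the same bound holds for any probability density on such a disc. By Fatou's lemma it passes to averages over discs and over sequences. Thus it holds for $L_\delta^n\sigma$ with $\sigma$ admissible, and hence for every natural measure.
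\end{proof}

\begin{theorem}[Main theorem]\label{thm:main}
Suppose the unperturbed system is neutral and satisfies (RA). Then it has a unique natural measure $h_0$. For every $N$ there are $k$, $C$ and $\delta_N>0$ such that, for $0\le\delta\le\delta_N$, every natural measure $h_\delta$ of $L_\delta$ satisfies
\begin{equation}\label{eq:main}
\Big|\int\varphi\,dh_\delta-\sum_{j=0}^N\delta^ju_j(\varphi)\Big|\le C\delta^{N+1}\|\varphi\|_{C^k}\qquad(\varphi\in C^\infty(M)).
\end{equation}
Here $u_0=h_0$ and, with $A_l$ given by \eqref{eq:Al},
\[
u_j=\sum_{\substack{l_1+\dots+l_i=j\\ i,\,l_1,\dots,l_i\ge1}}RA_{l_1}RA_{l_2}\cdots RA_{l_i}h_0 .
\]
The same conclusions hold if (RA) is replaced by the existence of a resolvent on $\cX$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:res} gives the resolvent. Natural measures lie in $\cX$ by Proposition \ref{prop:nat}, so uniqueness of $h_0$ follows from the injectivity of $Id-L_0$ on $V$. By Propositions \ref{prop:smooth} and \ref{prop:nat}, Theorem \ref{thm:all} applies. Condition (B1) for its remainder is \eqref{eq:main}. The formula for $u_j$ solves the recursion \eqref{eq:coef}.
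\end{proof}

\subsection{Necessity of rapid averaging}

\begin{theorem}\label{thm:conv}
Consider a neutral system for which $\Gamma(n)$ grows at most polynomially. The following are equivalent.
\begin{enumerate}
\item Condition (RA) holds.
\item $L_0$ has a resolvent on $\cX$.
\item Let $L_\delta$ be any smooth perturbation by Markov operators, and $(h_\delta)_{\delta\ge0}$ any bounded family of stationary probability measures. Then for each smooth $\varphi$, the function $h_\delta(\varphi)$ has an asymptotic expansion to all orders in $\delta$, with constant term $h_0(\varphi)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Item (3) concerns all smooth perturbations in the sense of Section \ref{sec:all}. The proof uses perturbations that restart the system with probability $\delta$. We do not claim that response to deterministic perturbations alone implies (RA).
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
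Theorems \ref{thm:res} and \ref{thm:all} give $(1)\Rightarrow(2)\Rightarrow(3)$. Assume (3), and fix a natural measure $h_0$ of $L_0$.

Slice a finite atlas into discs with planes in a cone and bounded $|\Pi|_q$. Let $\lambda$ be given by Lemma \ref{lem:cone} for this cone. Let $\mathcal P$ be the set of smooth probability densities with $\|\psi\|_{C^1}\le2$. By mollifying $\psi\in\mathcal P$, cutting off near the boundary and normalizing, we get probability densities $\psi_n$ supported in the interior, with
\[
\|\psi_n-\psi\|_{L^1}\le C\lambda^{n/2},\qquad\|\psi_n\|_{C^i}\le C_i\lambda^{-ni/2}.
\]
Let $\gamma_0$ be one of the discs. By Lemma \ref{lem:reg}(3) and the chain rule, $\nabla_l^q(\psi_n\circ\gamma_0)$ is bounded uniformly in $l\ge n$. Together with Lemma \ref{lem:reg}(2), applied to the slices of $m$, this shows that the elements of
\[
S=\{L_0^l\psi_n:\ \psi\in\mathcal P,\ l\ge n\ge1\}
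\]
are dominated by one regular family of order zero. So $S$ is a bounded set of probability measures, and $L_0S\subset S$.

Let $\sigma$ be a countable convex combination of elements of $S$. The Markov operators $u\mapsto(1-\delta)L_0u+\delta u(1)\sigma$ form a smooth perturbation. For $\delta>0$ they have the stationary measures
\[
h_\delta^\sigma=\delta\sum_{l\ge0}(1-\delta)^lL_0^l\sigma,
\]
which are dominated by $S$. Given an integer $s\geq1$, choose $c_1,\dots,c_s$ with $\sum c_i=1$ and $\sum c_ii^l=0$ for $1\le l<s$. By (3), for each $\sigma$ and $\varphi$ the quantity
\[
\Psi_\delta(\sigma,\varphi)=\delta^{-s}\Big(\sum_ic_ih_{i\delta}^\sigma(\varphi)-\sigma(1)h_0(\varphi)\Big)
\]
is bounded for $0<\delta\le1/(2s)$. By linearity this holds for all combinations $\sigma$ with coefficients in $\ell^1(S)$. Apply the uniform boundedness principle on $\ell^1(S)$, and then on the Fr\'echet space $C^\infty(M)$. We obtain $k$ and $C$ such that $|\Psi_\delta(\sigma,\varphi)|\le C\|\varphi\|_{C^k}$ for all such $\delta$ and all $\sigma\in S$.

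Put $P_0=P_1=1$. For $n\ge2$ put $n'=\lfloor n/2\rfloor$, $\delta=n^{-1/2}/(2s)$ and
\[
P_n(z)=z^{n'}\sum_ic_i\Big(i\delta\sum_{l<n'}(1-i\delta)^lz^l+(1-i\delta)^{n'}z^{n'}\Big).
\]
This is an averaging sequence. Let $\psi\in\mathcal P$ and $\sigma=L_0^{n'}\psi_{n'}$. Then $P_n(L_0)\psi$ and $\sum c_ih_{i\delta}^\sigma$ differ in total variation by at most $C(\lambda^{n'/2}+(1-\delta)^{n'})$. Therefore
\[
|(P_n(L_0)\psi)(\varphi)-h_0(\varphi)|\le Cn^{-s/2}\|\varphi\|_{C^k}.
\]
A smooth real $\psi$ with zero mean and $\|\psi\|_{C^1}\le1$ is the difference of the elements $1+\psi$ and $1$ of $\mathcal P$. Since $s$ is arbitrary and $\Gamma$ grows polynomially, (RA) holds with $r=1$.
\end{proof}

\subsection{Application: rapidly mixing partially hyperbolic maps}

\begin{corollary}
The expansion \eqref{eq:main} holds to all orders, for every deterministic or random perturbation \eqref{eq:Ldelta} of each of the following $C^\infty$ diffeomorphisms of closed manifolds.
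\begin{enumerate}
\item A partially hyperbolic $f$ for which $\|Df^n|_{E^c}\|$ grows at most polynomially, and which is rapidly mixing in the following sense. There is a probability measure $\nu$, and for each $s$ there is $k$, such that
\[
|\sigma(\varphi\circ f^n)-\nu(\varphi)|\le Cn^{-s}\|\varphi\|_{C^k},
\]
uniformly over probability measures $\sigma$ with uniformly H\"older densities on unstable plaques of a fixed size.
\item The time-one map of a contact Anosov flow, for example a geodesic flow in negative curvature, in any dimension.
\item An ergodic automorphism of a torus or of a compact nilmanifold.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) and (2) take $F=E^s\oplus E^c$. In (3) take the bundle given by the generalized eigenspaces with eigenvalues of modulus at most one. In all cases the system is neutral and $\Gamma$ grows polynomially.

For (1), recall that the unstable foliation is absolutely continuous: in a foliation box, the conditional measures of $m$ on plaques have uniformly H\"older densities \cite{P}. Let $\psi$ be real with zero mean and $\|\psi\|_{C^1}\le1/2$. Disintegrating $(1+\psi)\,dm$ and $dm$ along plaques and subtracting gives (RA), with $r=1$ and $P_n=z^n$.

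In (2) and (3), correlations of H\"older functions with respect to the smooth invariant volume decay exponentially, by \cite{L} and \cite{GoSp} respectively. This implies (RA).
\end{proof}

\begin{remark}
Item (1) contains the systems of \cite{D}, where $Df^n|_{E^c}$ is bounded because $E^c$ is spanned by invariant vector fields. Item (3) includes automorphisms with nontrivial Jordan blocks for eigenvalues on the unit circle. Their center is not isometric, so they lie outside the setting of \cite{D} even at first order.
\end{remark}

\subsection{Application: Lyapunov exponents}

\begin{corollary}\label{cor:lyap}
Let $f$ be a neutral diffeomorphism of a closed manifold satisfying (RA), and let $g_\delta$ be a smooth family with $g_0=f$. Let $TM=E_1\oplus E_2$ be an invariant splitting in which $E_1$ dominates $E_2$, and let $E_1^\delta$ be the continuation of $E_1$. Then the integrated sum of the Lyapunov exponents along $E_1^\delta$,
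\[
\int\log\big|\det Dg_\delta|_{E_1^\delta}\big|\,dh_\delta ,
\]
has an asymptotic expansion to all orders in $\delta$. The expansion is the same for all natural measures $h_\delta$.
\end{corollary}

For a partially hyperbolic $f$, the choices $E_1=E^u$ and $E_1=E^u\oplus E^c$ give the full expansion of the sum of the center exponents. For time-one maps of geodesic flows on surfaces, its leading term was studied in \cite{D}.

\begin{proof}
By domination, $f$ acts on $\mathrm{Hom}(E_1,E_2)$ as a contraction for an adapted Euclidean norm. Approximate the two bundles and this norm by smooth ones. The resulting unit disc bundle $\pi:\tilde M\to M$ is a neighborhood of $E_1$ in the Grassmann bundle. For small $\delta$, the lift $\tilde g_\delta$ maps $\tilde M$ into its interior and contracts the fibers by a factor $\kappa<1$.

The lift of $f$ is neutral, with $\tilde F=(D\pi)^{-1}F$ and $\tilde\Gamma\le C\Gamma$. Let $\tilde L$ be its transfer operator and $\iota:M\to\tilde M$ the zero section. We have $D\iota(F)\subset\tilde F$, and $D\iota(TM)+\tilde F=T\tilde M$ along $\iota$. So for small $\eta$, both $\pi$ and $\iota$ pull back $\eta$-pairs to $C\eta$-pairs, up to a constant factor in the phase. Hence $\pi_*$ and $\iota_*$ preserve boundedness.

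Let $v$ range over a bounded subset of $\ker\pi_*$. By Lemma \ref{lem:dec},
\[
v=(Id-\iota_*\pi_*)v=(Id-\iota_*\pi_*)\psi+\Lambda^{-1}(Id-\iota_*\pi_*)w.
\]
Use the contraction of the fibers for the first term and Proposition \ref{prop:growth} for the second. For some $b$ and $p$ this gives
\[
|(\tilde L^nv)(\varphi)|\le C\big(\kappa^n\Lambda^j+\Gamma(n)^b\Lambda^{-1}\big)\|\varphi\|_{C^p}.
\]
Take $\Lambda=\kappa^{-n/(j+1)}$. Proposition \ref{prop:growth} and Lemma \ref{lem:interp} then give $\tilde L^nv=O(\kappa_1^n)$ for some $\kappa_1<1$. So $R_1=\sum\tilde L^n$ inverts $Id-\tilde L$ on $\ker\pi_*$ and preserves boundedness.

Since $\pi_*\tilde L=L_0\pi_*$, a fixed point of $\tilde L$ with zero mass lies in $\ker\pi_*$, and so vanishes. For $u$ of zero mass put $u'=\iota_*R\pi_*u$. Then $u-(Id-\tilde L)u'\in\ker\pi_*$, and
\[
\tilde Ru=u'+R_1\big(u-(Id-\tilde L)u'\big)
\]
defines a resolvent for $\tilde L$. Thus Theorem \ref{thm:main} applies on $\tilde M$.

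Suppose $h_\delta$ arises from an admissible $\sigma$. The continuous section $E_1^\delta$ attracts $\tilde M$ uniformly along the fibers. So the lift of $h_\delta$ to this section is a natural measure arising from $\iota_*\sigma$, for any cone containing $D\iota(\cK)$. Finally, $\log|\det Dg_\delta|_H|$ is smooth in $\delta$ and $H\in\tilde M$. Expand it in $\delta$ and apply \eqref{eq:main} to each coefficient.
\end{proof}

\subsection{Application: a hyperbolic map coupled to a rotation}

Let $f(x,y)=(Ax,y+\alpha)$ on $\mathbb T^2\times\mathbb T$, with $A$ a hyperbolic automorphism and $\alpha$ irrational. This map is neutral, with $F=E^s\oplus\R\partial_y$ and $\Gamma(n)\le C(n+1)$.

The densities $e_l=e^{2\pi ily}$, $l\ne0$, have zero mass and satisfy $L_0e_l=e^{-2\pi il\alpha}e_l$. These eigenvalues accumulate at $1$. So on any normed space containing the $e_l$ there is no convergence to equilibrium, and $Id-L_0$ has no bounded inverse. Both (LR2) and (LR3) of \cite{GS} fail.

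\begin{proposition}
The equivalent conditions of Theorem \ref{thm:conv} hold for $f$ if and only if $\alpha$ is Diophantine, that is, $|1-e^{2\pi il\alpha}|^{-1}\le C|l|^p$ for some $C,p$ and all $l\ne0$.
\end{proposition}

\begin{proof}
The $e_l$ are constant along unstable lines, so they form a bounded set by Lemma \ref{lem:phase}. If $L_0$ has a resolvent on $\cX$, then (B1) for the $Re_l$, tested on $e^{-2\pi ily}$, is the Diophantine condition.

Conversely, given an integer $s\geq1$, put $n_1=\lfloor n/(2s)\rfloor+1$ and
\[
P_n(z)=z^{\lfloor n/2\rfloor}\Big(\frac1{n_1}\sum_{i<n_1}z^i\Big)^s.
\]
Split $\varphi$ into its average over $x$ and a remainder. The contribution of the remainder to (RA) is exponentially small, since $A$ is exponentially mixing for $C^1$ functions. For the average, the constant Fourier mode is killed by $\int\psi\,dm=0$, and $|P_n(e^{2\pi il\alpha})|\le(C_s|l|^p/n)^s$ for $l\ne0$. This gives (RA) with $r=1$ and any $k\ge ps+2$.
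\end{proof}

Thus for Diophantine $\alpha$, every smooth coupling of the two factors has response to all orders. The example also shows that the form of \eqref{eq:main} cannot be much improved. Take $g_\delta(x,y)=(Ax,y+\alpha+\delta)$. Volume is a natural measure for every $\delta$, so $u_j=0$ for $j\ge1$. There are infinitely many fractions $a/q$ with $0<\delta:=a/q-\alpha\le q^{-2}$. For such $\delta$, the product of Lebesgue measure on $\mathbb T^2$ with the uniform measure on $q^{-1}\mathbb Z/\mathbb Z$ is another natural measure. Testing \eqref{eq:main} on $\cos(2\pi qy)$ gives $1\le Cq^{k-2N-2}$, and hence $k\ge2N+2$. So the regularity of the observable must grow with the order, the natural measure need not be unique for $\delta>0$, and the response series need not sum to $h_\delta$.

\end{document}
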